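# Long-time tails in the asymmetric exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exclusion process on $\mathbb Z^d$, $d\ge3$, with finite range jump rates of arbitrary asymmetry, in equilibrium at any density. Let $C(t)$ be the space-summed time correlation of two local observables, with the conserved part removed. We prove that $t^{d/2}C(t)$ converges, at an algebraic rate, to the constant predicted by mode coupling theory. In particular, the current autocorrelation has the tail $t^{-d/2}$ predicted by van Beijeren, Kutner and Spohn. Its amplitude is determined by the compressibility, the curvature of the mean current and the Green–Kubo diffusion matrix. No small parameter is assumed.

## 1 Introduction

Kinetic theory suggests that a fluid forgets a velocity fluctuation exponentially fast. This was widely believed until 1970, when Alder and Wainwright [AW] saw in simulations of hard disks and spheres that the decay is only of order $t^{-d/2}$. An explanation followed at once [EHL]. A current couples to products of two conserved modes, and such products relax only by diffusion. The resulting *mode coupling theory* predicts both the exponent and the amplitude of these long-time tails [PR].

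The mathematical obstacle is that the tail is a small correction to hydrodynamics. The dynamics must be followed up to time $t$ with an error below $t^{-d/2}$, while the interaction remains of order one.

The standard test case is the asymmetric simple exclusion process. Its generator acts on functions of $\eta\in\{0,1\}^{\mathbb Z^d}$ by
$$Lf(\eta)=\sum_{x,y}p(y-x)\,\eta_x(1-\eta_y)\,[f(\eta^{xy})-f(\eta)],$$
where $\eta^{xy}$ is $\eta$ with the sites $x,y$ exchanged. In 1985 van Beijeren, Kutner and Spohn [BKS] applied mode coupling theory to such driven lattice gases. They predicted that the diffusivity grows like $t^{1/3}$ in $d=1$ and like $(\log t)^{2/3}$ in $d=2$. For $d\ge3$ they predicted that it is finite and that the current correlation decays like $t^{-d/2}$.

Much is known about the first two predictions. Landim, Quastel, Salmhofer and Yau [LQSY] proved superdiffusivity for $d=1,2$. The exponent $1/3$ was obtained by Quastel and Valkó [QV] and by Balázs and Seppäläinen [BS]. Yau [Y] obtained the exponent $2/3$ for the Laplace transform.

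For $d\ge3$, Esposito, Marra and Yau [EMY] derived the diffusive limit, and Landim and Yau [LY] solved the fluctuation-dissipation equation. Chang, Landim and Olla [CLO] proved that the equilibrium fluctuations are Gaussian. Cannizzaro, Gubinelli and Toninelli [CGT] proved the analogous result for the stochastic Burgers equation. These works identify the diffusion matrix, which is a regularized time integral of the current correlation. They do not give the decay of the integrand.

Sharp decay laws are known for reversible dynamics, by Janvresse, Landim, Quastel and Yau [JLQY] for zero range processes and by Gu and Yang [GY] for non-gradient exclusion. They describe the contribution of a *single* density mode, which drops out of the summed correlations considered here. For symmetric simple exclusion the two-mode contribution can be computed by duality, but the current has no tail there.

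We prove the prediction for $d\ge3$, pointwise in time and with the exact amplitude. To our knowledge, neither the amplitude nor the exponent had been established for a driven lattice gas in these dimensions. The proof is loosely inspired by the method by which Erdős, Salmhofer and Yau [ESY] controlled the random Schrödinger equation beyond the kinetic time scale.

## 2 Statement of main result

Let $d\ge3$. Assume that $p\ge0$, $p(0)=0$, and $p(z)=0$ for $|z|>r_0$. Put
$$s(z)=\tfrac12(p(z)+p(-z)),\qquad a(z)=\tfrac12(p(z)-p(-z)),\qquad m=\sum_z z\,p(z),$$
and assume that the support of $s$ generates $\mathbb Z^d$. All Bernoulli measures are invariant. We start the process from the one with density $\rho\in(0,1)$ and write $\chi=\rho(1-\rho)$.

A function $f$ is *local* if it depends on finitely many sites. Its translates are $\tau_xf$, with $\tau_x\eta_0=\eta_x$. Its mean at density $\rho$ is a polynomial $\bar f(\rho)$. For local $f,g$ define
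$$C_{g,f}(t)=\sum_x{\rm Cov}\big(g(\eta(0)),\,\tau_xf(\eta(t))\big)-\chi\,\bar g'(\rho)\bar f'(\rho).$$
The current is $j=\sum_z z\,p(z)\eta_0(1-\eta_z)$, so $\bar j=m\rho(1-\rho)$. Let $\mathbf c(t)$ be the symmetric part of the matrix $\chi^{-1}C_{j_\alpha,j_\beta}(t)$. The Green–Kubo diffusion matrix is
$$D=D^0+\int_0^\infty \mathbf c(t)\,dt,\qquad D^0=\tfrac12\sum_z s(z)\,zz^T. \tag{1}$$

**Theorem 1** [Long-time tail]. *The integral in (1) converges absolutely and $D\ge D^0$. There is $\nu=\nu(d)\in(0,1/2)$ such that, for all local $f,g$, as $t\to\infty$,*
$$C_{g,f}(t)=\frac{\chi^2\,\bar f''(\rho)\,\bar g''(\rho)}{2\,(8\pi t)^{d/2}\sqrt{\det D}}+O(t^{-d/2-\nu}). \tag{2}$$

The function $S(x,t)=\chi^{-1}{\rm Cov}(\eta_x(t),\eta_0(0))$ is the law of a second class particle. Let $\Sigma(t)$ be its covariance matrix.

**Corollary 2** [Current and second class particle]. *Let $\mathbf B=2\chi(8\pi)^{-d/2}(\det D)^{-1/2}mm^T$. Then $\mathbf c(t)=\mathbf B\,t^{-d/2}+O(t^{-d/2-\nu})$, and*
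$$\Sigma(t)=2Dt-\begin{cases}8\mathbf B\sqrt t+O(t^{1/2-\nu}),&d=3,\\ 2\mathbf B\log t+O(1),&d=4,\\ O(1),&d\ge5.\end{cases}$$

To explain the proof, expand an observable in products of centered occupation variables, and call each factor a *line*. Lines move, split and merge. Three steps have loose analogues in [ESY].

1. The self-energy of a line is resummed into the reference dynamics.
2. The expansion is stopped at an order $K$ that diverges with time. A gain from each unwanted collision beats the growth in $K$.
3. What remains is estimated by a crude norm bound for the full evolution.

The role of the ladder graph is played by two renormalized lines that never meet.

Unlike [ESY], we have no small coupling and no oscillatory integrals, so the self-energy must be resummed to all orders. The gain comes from transience. Lines with momenta of size $\kappa$ meet with amplitude $\kappa^{d/2}$, while an error $o(\kappa)$ is affordable. This fails in $d=2$, as it should.

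Several tools come from elsewhere. The line representation and the use of weights in the number of lines are from [LY, SVY]; see also [KLO]. Exponential spatial weights go back to Agmon and Davies. A renormalized line is the corrector of homogenization theory, and [GY] also combines correctors with a chaos expansion. The final iteration over scales is in the spirit of [AL, BKL]. We have not optimized $\nu$.

## 3 The renormalized expansion

Constants $C,c$ may depend on $d,p,\rho$ and on the local functions considered. When $C$ is an exponent it depends only on $d$.

### 3.1 Lines and Vertices

Put $\xi_x=(\eta_x-\rho)/\sqrt\chi$. The products $\xi_A=\prod_{x\in A}\xi_x$ over finite sets $A$ form an orthonormal basis of $L^2$, whose norm we denote by $\|\cdot\|_2$. Let $\mathcal H_n$ be the $\ell^2$ space of translation classes of $n$-point sets, and let $\mathcal H=\bigoplus_{n\ge2}\mathcal H_n$. We call $n=|A|$ the *degree*, and write $u_n$ for the components of $u\in\mathcal H$.

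For $f=\sum_A\hat f(A)\xi_A$ define $[f]\in\mathcal H$ by $[f](A)=\sum_x\hat f(A+x)$. The omitted degree one is responsible for the term $\chi\bar g'\bar f'$. Hence
$$C_{g,f}(t)=\langle[g],u(t)\rangle,\qquad u(t):=[e^{tL}f].$$

Using $\xi_x^2=1+(1-2\rho)\chi^{-1/2}\xi_x$ on each bond, one finds the standard representation $L=L_s+L_a+J-J^*$, where
$$\begin{aligned}
L_su(A)&=\sum_{x\in A,\,y\notin A}s(y-x)\,[u(A^{xy})-u(A)],\\
L_au(A)&=(1-2\rho)\sum_{x\in A,\,y\notin A}a(y-x)\,u(A^{xy}),\\
Ju(A)&=2\sqrt\chi\sum_{\{x,y\}\subset A}a(y-x)\,[u(A\setminus y)-u(A\setminus x)].
\end{aligned}$$
Here $A^{xy}$ is $A$ with $x$ moved to $y$. The vertex $J$ annihilates translation invariant functions of degree one, so $L$ acts on $\mathcal H$. The adjoint $L^*$ is obtained by changing $a$ to $-a$. If $nu\in\mathcal H$, then
$$\|Lu\|\le C\|nu\|,\qquad -\langle u,Lu\rangle=\mathcal D(u):=\tfrac12\sum_A\sum_{x\in A,\,y\notin A}s(y-x)\,[u(A^{xy})-u(A)]^2 .$$
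In such formulas $A$ runs over translation classes. We write $\|E\|_{-1}=\sup_u|\langle E,u\rangle|/\mathcal D(u)^{1/2}$.

Let $\ell(A)=1+{\rm diam}\,A$, so that $n\le C\ell^d$. Let $\mathcal S$ be the space of $u$ with $\|\ell^Nu\|<\infty$ for all $N$. By the graphical construction, on bounded time intervals $e^{tL}f$ is uniformly within $Ce^{-R}$ of a function of the sites $|x|\le R$. Thus $u(t)$ is continuously differentiable in $\mathcal S$, $\dot u=Lu$, and $\|u(t)\|$ is nonincreasing.

For local $\varphi$ we have $2\sum_{|A|=2}[\varphi](A)=\chi\bar\varphi''(\rho)$, and $L\varphi$ has mean zero at every density. By density of local functions in $\mathcal S$, this gives the conservation law
$$2\sum_{|A|=2}u(t,A)=\chi\bar f''(\rho)\qquad\text{for all }t. \tag{3}$$

We also use labelled lines. Let $\mathbb X_n=(\mathbb Z^d)^n/\mathbb Z^d$, with $\|F\|^2=\frac1{n!}\sum_x|F(x)|^2$. Each $u\in\mathcal H_n$ defines a symmetric function $U$ of the same norm, which we set to zero where two coordinates coincide. Conversely, a symmetric $F$ restricts to an element $\iota F\in\mathcal H_n$, with $\|\iota F\|\le\|F\|$. Let $T_{j,z}$ shift the $j$-th coordinate by $z$, and put $\|\nabla U\|^2=\sum_j\sum_{|z|\le r_0}\|(T_{j,z}-1)U\|^2$.

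Let $V(A)$ be the number of pairs in $A$ at distance at most $r_0$. Let ${\rm sep}(A)$ be the smallest distance between two points of $A$.

**Lemma 3** [Collisions]. *For $u\in\mathcal H_n$,*
$$\langle u,Vu\rangle\le Cn^{5/3}\mathcal D(u),\qquad \|\nabla U\|^2\le Cn^2\mathcal D(u),\qquad \|u/{\rm sep}\|^2\le Cn^3\mathcal D(u).$$

*Proof.* The operator $L_s$ generates symmetric exclusion $A_t$. Its one-point function is at most $\min(1,Cnt^{-d/2})$. By Liggett's inequality [L, Prop. VIII.1.7], for deterministic $A_0$ and $x\ne y$,
$$\mathbb P(x,y\in A_t)\le \mathbb P(x\in A_t)\,\mathbb P(y\in A_t).$$
Hence $e^{tL_s}V\le Cn\min(1,nt^{-d/2})$, and $\Psi=\int_0^\infty e^{tL_s}V\,dt\le Cn^{1+2/d}$.

The function $\psi=\Psi+\sup\Psi$ is positive and satisfies $-L_s\psi=V$. Sum the elementary inequality $(\psi'-\psi)(u'^2/\psi'-u^2/\psi)\le(u'-u)^2$ over all moves. This gives $\langle u,(V/\psi)u\rangle\le\mathcal D(u)$, and the first bound follows since $1+2/d\le5/3$.

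Splitting the moves of $U$ into allowed and blocked ones gives
$$\sum_{j,z}s(z)\|(T_{j,z}-1)U\|^2\le2\mathcal D(u)+C\langle u,Vu\rangle.$$
The support of $s$ generates $\mathbb Z^d$, so the second bound follows. For the third, apply Hardy's inequality on $\mathbb Z^d$ in the variable $x_i$ to bound $\|U/(1+|x_i-x_j|)\|^2$, and sum over the pairs $i,j$. ∎

### 3.2 Renormalization

Let $\succ$ be the lexicographic order. The generator acts on one line by
$$L\xi_0=\sum_yq(y)(\xi_y-\xi_0)+2\sqrt\chi\sum_{y\succ0}a(y)(1-\tau_{-y})\xi_0\xi_y,\qquad q=s-(1-2\rho)a. \tag{4}$$
The splitting term is governed by
$$w_\alpha=2\sqrt\chi\sum_{y\succ0}y_\alpha a(y)\,\xi_0\xi_y,\qquad\text{for which}\quad [j_\alpha]=-\sqrt\chi\,[w_\alpha].$$
For $0<\mu\le1$ we resum all self-energy insertions of duration up to about $1/\mu$:
$$h^\mu_\alpha=\int_0^\infty e^{-\mu t}[e^{tL}w_\alpha]\,dt,\qquad k\cdot D_\mu k=k\cdot D^0k+\langle k\cdot h^\mu,k\cdot[w]\rangle .$$
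Here $D_\mu$ is symmetric, and it equals $D^0+\int_0^\infty e^{-\mu t}\mathbf c(t)\,dt$.

Functions on $\mathbb X_n$ are superpositions of waves $e^{i\sum_j k_j\cdot x_j}$, with $k_j\in[-\pi,\pi)^d$ and $\sum_j k_j=0$ modulo $2\pi$. We identify functions of $k$ with Fourier multipliers. The reference dynamics is generated by
$$H_0=-\sum_{j=1}^nk_j\cdot D_\mu k_j .$$

### 3.3 The Stopping Rule

One weight controls both the number of lines and their spread:
$$\theta_\mu=\exp\Big\{c_0\big(n^{12}+\log\ell+\sqrt\mu\,\ell\big)^{1/72}\Big\}.$$

**Proposition 4** [Weighted estimate]. *If $c_0>0$ is small enough, then for all $0<\mu\le1$ and $t\ge0$,*
$$\|\theta_\mu u(t)\|\le Ce^{\mu t/2},\qquad \mu\|\theta_\mu h^\mu\|^2+\mathcal D(\theta_\mu h^\mu)\le C .$$
*Moreover $h^\mu_\alpha\in\mathcal S$ and $(\mu-L)h_\alpha^\mu=[w_\alpha]$.*

The proof is in Section 3.6. We draw three conclusions.

First, $\langle k\cdot h^\mu,k\cdot[w]\rangle=\mu\|k\cdot h^\mu\|^2+\mathcal D(k\cdot h^\mu)\ge0$. Since $[w]$ has finite support, Proposition 4 and Lemma 3 also bound this quantity from above. Thus $D^0\le D_\mu\le C$.

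Second, the resummation error is small:
$$\delta(\mu):=\mu+\sqrt\mu\,\|h^\mu\|\le C\exp(-c|\log\mu|^{1/72}). \tag{5}$$
On $\{\ell\ge\mu^{-1/4}\}$ this follows from $\mu\|\theta_\mu h^\mu\|^2\le C$ and the term $\log\ell$ in the weight. On the complement, Lemma 3 gives
$$\mu\|1_{\ell<\mu^{-1/4}}h^\mu\|^2\le\sqrt\mu\,\|h^\mu/\ell\|^2\le C\sqrt\mu\sum_n n^3e^{-2c_0n^{1/6}}\mathcal D(\theta_\mu h^\mu_n)\le C\sqrt\mu .$$

Third, let $T$ be large. We stop the expansion at degree
$$K=\lceil(\log T)^{100}\rceil .$$
Let $\Pi_\mu$ be the indicator of $\{n\le K,\ \ell\le K/\sqrt\mu\}$. Outside this set $\theta_\mu\ge\exp(c_0K^{1/72})$, which exceeds every power of $T$. Hence, for $T^{-1}\le\mu\le1$ and $1\le t\le T$,
$$\|\ell^d(1-\Pi_\mu)h^\mu\|+\|\ell^d(1-\Pi_{1/t})u(t)\|=O(T^{-\infty}). \tag{6}$$
The norm $\|\ell^du\|$ controls $\|Lu\|$, $\mathcal D(u)^{1/2}$ and the $\ell^1$ norm of $u_2$.

### 3.4 The Dressed Lines

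Fix $T^{-1}\le\mu\le1$, put $r=K/\sqrt\mu$, and let $0<\kappa\le1/r$. A function on $\mathbb X_n$, $2\le n\le K$, is *slow* if its Fourier transform is supported in $\max_j|k_j|\le\kappa$. There $\sum_jk_j=0$ holds in $\mathbb R^d$, since $K\kappa\le1$.

A local function is *anchored* if it is a combination of products $\xi_B$ for which $0$ is the lexicographically first point of $B$. Let $h_\alpha$ be the anchored function, with terms of degree at least two, such that $[h_\alpha]=\Pi_\mu h^\mu_\alpha$.

Let $\Theta(x)$ be the indicator that $|x_i-x_j|>12r$ for all $i\ne j$. We insert local functions on the first two lines by setting
$$\mathcal I(F;f,g)=\frac1{n!}\sum_{x\in\mathbb X_n}\Theta(x)F(x)\,\big[\tau_{x_1}f\;\tau_{x_2}g\;\xi_{x_3}\cdots\xi_{x_n}\big].$$
We abbreviate $\mathcal I(F;f)=\mathcal I(F;f,\xi_0)$ and $\mathcal I(F)=\mathcal I(F;\xi_0)$. For symmetric $F$ we have $\mathcal I(F)=\iota(\Theta F)$. The dressed version of $F$ is
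$$\mathcal RF=\mathcal I(F)-in\sum_\alpha\mathcal I(k_{1\alpha}F;h_\alpha).$$
The following is the main technical result. It says that slow dressed lines move independently.

**Theorem 5.** *Let $T$ be large, and let $F$ be slow and symmetric, with $2\le n\le K$ and $\|F\|\le1$. Then $\|\mathcal RF-\iota F\|\le r^C\kappa$, and $L\mathcal RF-\mathcal RH_0F=E_1+E_2$ with*
$$\|E_1\|_{-1}\le K^C\delta(\mu)\,\kappa+r^C\kappa^{3/2},\qquad\|E_2\|\le r^C\kappa^3 .$$

### 3.5 Proof of the main technical theorem

Call a local function *admissible* if its $L^2$ norm is at most $r^C$ and it involves only sets $B\subset\{|x|\le2r\}$ with $1\le|B|\le K+1$ and diameter at most $2r$. The functions $\xi_0$, $L\xi_0$, $w_\alpha$, $h_\alpha$ and $Lh_\alpha$ are admissible, because $\|h_\alpha\|_2\le Cr$ and $\|Lh_\alpha\|_2\le Cr^d\|h_\alpha\|_2$.

**Counting.** For admissible $f,g$,
$$\|\mathcal I(F;f,g)\|\le Cr^d\|F\|\|f\|_2\|g\|_2,\qquad \|\mathcal I(F;f)\|\le\|F\|\|f\|_2\ \text{ if $f$ is anchored}. \tag{7}$$
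Indeed, a set occurring in $\mathcal I$ splits in a unique way into $n$ well separated clusters. There are $n!$ ways to label them and at most $Cr^{2d}$ choices of $x_1,x_2$. If $f$ is anchored and $g=\xi_0$, the labelling determines $x_1,x_2$. Now (7) follows from the Cauchy–Schwarz inequality. The argument still works if $\Theta$ is replaced by any function bounded by one and supported where all distances exceed $10r$.

**The gain from a collision.** Let $G$ be slow. Fix all coordinates except $x_i$. In that variable $G$ has frequencies at most $\kappa$, so its supremum is at most $C\kappa^{d/2}$ times its $\ell^2$ norm. Hence
$$\|1_{|x_i-x_j|\le14r}\,G\|\le C(r\kappa)^{d/2}\|G\|\le r^C\kappa^{3/2}\|G\|. \tag{8}$$
Together with (7), this proves the bound on $\mathcal RF-\iota F$.

A *contact vector* is an element of $\mathcal H$ supported on sets with at most $3K$ points, two of which are within distance $20r$. By Lemma 3, a contact vector satisfies
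$$\|E\|_{-1}\le CK^{3/2}r\|E\|. \tag{9}$$
We write $X\simeq Y$ if $X-Y$ is the sum of a vector with $\|\cdot\|_{-1}\le r^C\kappa^{3/2}$ and a vector with $\|\cdot\|\le r^C\kappa^3$. Since $n\le r$, this relation is preserved by multiplication by $n$ and by sums of $r^C$ terms.

**Moving an insertion.** Group the terms of an admissible $f$ by their first point. This gives $f=\sum_{|b|\le2r}\tau_bf^b$ with anchored $f^b$. For slow $G$ with $\|G\|\le1$,
$$\mathcal I(G;f,g)\simeq\sum_b\mathcal I(e^{-ik_1\cdot b}G;f^b,g). \tag{10}$$
To see this, change variables $x_1\to x_1-b$ in the $b$-th term. The only error is the change in $\Theta$. It is supported where all distances exceed $10r$ and some $|x_1-x_i|\le14r$. It therefore produces a contact vector, which is negligible by (7), (8) and (9). The same rule holds for the second insertion.

Put $f^\circ=\sum_bf^b$. Suppose that $\|G\|\le\kappa$, and that $f$ or $g$ has only terms of degree at least two. Then replacing $e^{-ik_1\cdot b}$ by $1$ in (10) costs a contact vector of norm at most $r^C\kappa^2$. So in this case
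$$\mathcal I(G;f,g)\simeq\mathcal I(G;f^\circ,g),\qquad\text{and likewise}\quad \mathcal I(G;f,g)\simeq\mathcal I(G;f,g^\circ). \tag{11}$$

**Bare lines.** The factors in $\mathcal I(F)$ and $\mathcal I(\,\cdot\,;h_\alpha)$ depend on sets at distance greater than $r_0$. Hence $L$ acts on them by the Leibniz rule. By symmetry, $L\mathcal I(F)=n\mathcal I(F;L\xi_0)$. We insert (4) and use (10).

The linear part of (4) gives $\mathcal I(\sum_j\lambda(k_j)F)$, where
$$\lambda(k)=\sum_yq(y)(e^{-ik\cdot y}-1)=i(1-2\rho)\,m\cdot k-k\cdot D^0k+O(|k|^3).$$
The drift cancels because $\sum_jk_j=0$. The quadratic part of (4) gives the multipliers $1-e^{ik_1\cdot y}=-ik_1\cdot y+O(\kappa^2)$, and the remainder yields a negligible contact vector. Thus
$$L\mathcal I(F)\simeq-\mathcal I\Big(\sum_jk_j\cdot D^0k_j\,F\Big)-in\sum_\alpha\mathcal I(k_{1\alpha}F;w_\alpha). \tag{12}$$

**The dressed line.** Let $G=k_{1\alpha}F$. This function is symmetric in $x_2,\dots,x_n$, so
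$$L\mathcal I(G;h_\alpha)=\mathcal I(G;Lh_\alpha)+(n-1)\,\mathcal I(G;h_\alpha,L\xi_0).$$
By (4), $(L\xi_0)^\circ=0$. Hence the last term is $\simeq0$ by (11).

The function $Lh_\alpha$ has mean zero. Its linear part is $\sum_b\gamma_\alpha(b)\xi_b$, where, by (4) for $L^*$,
$$\gamma_\alpha(b)=\mathbb E[h_\alpha\,\tau_bL^*\xi_0]=-2\sqrt\chi\sum_{y\succ0}a(y)\,\mathbb E[h_\alpha(\tau_b-\tau_{b-y})\xi_0\xi_y].$$
Summation by parts gives
$$\sum_b\gamma_\alpha(b)=0,\qquad\sum_bb_\beta\gamma_\alpha(b)=\langle h^\mu_\alpha,[w_\beta]\rangle .$$
By (10) and Taylor's formula, the linear part therefore contributes $-i\sum_\beta\langle h_\alpha^\mu,[w_\beta]\rangle\,\mathcal I(k_{1\beta}G)$, up to $\simeq$.

By (11), the remaining part of $Lh_\alpha$ may be replaced by $-w_\alpha+e_\alpha$. Here $e_\alpha$ is anchored and admissible, has only terms of degree at least two, and
$$[e_\alpha]=L[h_\alpha]+[w_\alpha]=\mu h^\mu_\alpha-L(1-\Pi_\mu)h_\alpha^\mu .$$
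By (6), $r\|e_\alpha\|_2\le2K\delta(\mu)$. The second bound in (7), together with (9), gives
$$\|n\,\mathcal I(G;e_\alpha)\|_{-1}\le K^C\delta(\mu)\,\kappa. \tag{13}$$

Multiply these contributions by $-in$, sum over $\alpha$, and add (12). The terms with $w_\alpha$ cancel. The linear part of $Lh_\alpha$ changes $D^0$ into $D_\mu$. We obtain
$$L\mathcal RF\simeq\mathcal I(H_0F)-in\sum_\alpha\mathcal I(k_{1\alpha}F;e_\alpha).$$
Finally, $\|\mathcal RH_0F-\mathcal I(H_0F)\|\le r^C\kappa^3$ by (7). With (13), this proves Theorem 5. ∎

### 3.6 Proof of the weighted estimate

Let $\phi=\min(\log\theta_\mu,N)$ and $\theta=e^\phi$, with $N$ arbitrary. We claim that for all $u\in\mathcal S$,
$$\langle\theta^2u,Lu\rangle\le-\tfrac12\mathcal D(\theta u)+\tfrac\mu2\|\theta u\|^2. \tag{14}$$

Consider a change of configuration that alters $\ell$ by at most $2r_0$. If $n$ is unchanged, then $\phi$ changes by at most $C\varepsilon$, where
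$$\varepsilon=c_0n^{-10}(\ell^{-1}+\sqrt\mu).$$
If $n$ changes by one, then $\phi$ changes by at most $Cc_0n^{-5/6}$.

Put $g=\theta u$ and $b_n=\mathcal D(g_n)^{1/2}+\sqrt\mu\|g_n\|$. By Lemma 3,
$$\varepsilon_n:=\|\varepsilon g_n\|\le Cc_0n^{-8}b_n .$$
Since $\langle\theta^2u,Lu\rangle=-\mathcal D(g)+\langle g,(\theta L\theta^{-1}-L)g\rangle$, it suffices to bound the last term by $Cc_0\sum_nb_n^2$.

*The term $L_s$.* After symmetrization, a move $A\to A'$ carries the factor $\cosh(\phi(A)-\phi(A'))-1$. The contribution of degree $n$ is at most $Cn\varepsilon_n^2$.

*The term $L_a$.* Let $G$ be the labelled version of $g_n$, and define $\theta$ on $\mathbb X_n$ by the same formula. Then $L_a$ is the compression of $(1-2\rho)\sum_za(z)\sum_j(T_{j,z}-1)$ to distinct coordinates.

Fix $z$, and write $\nabla_j=T_{j,z}-1$ and $P_j=\prod_{l<j}T_{l,z}$. Shifting all coordinates is the identity on $\mathbb X_n$, so $\sum_j\nabla_jP_j=0$. Therefore
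$$\sum_j\nabla_j=\sum_j\nabla_j(1-P_j)=-\sum_{i<j}\nabla_jP_i\nabla_i .$$
Conjugation by $\theta$ adds to each of the three factors a shift multiplied by a function that is $O(\varepsilon)$. These shifts change $\varepsilon$ only by a bounded factor.

A term with exactly one such correction retains an outer gradient, so its form on $G$ is at most $C\varepsilon_n\|\nabla G\|$. The other terms are at most $C\varepsilon_n^2$. By Lemma 3, the total is at most $Cn^2\varepsilon_n(nb_n+\varepsilon_n)\le Cc_0b_n^2$.

*The term $J-J^*$.* Its contribution is $\langle g,(\theta J\theta^{-1}-\theta^{-1}J\theta)g\rangle$, which equals
$$4\sqrt\chi\sum_A\sum_{\{x,y\}\subset A}a(y-x)\,g(A)\,\big[\omega_y\,g(A\setminus y)-\omega_x\,g(A\setminus x)\big],$$
where $\omega_x=\sinh(\phi(A)-\phi(A\setminus x))$. For $|A|=n+1$ we have $|\omega_x|\le Cc_0n^{-5/6}$ and $|\omega_x-\omega_y|\le C\varepsilon(A\setminus x)$. Use $|a|\le s$, the Cauchy–Schwarz inequality and Lemma 3. These sets contribute at most
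$$C\langle g_{n+1},Vg_{n+1}\rangle^{1/2}\big(c_0n^{-5/6}b_n+\sqrt n\,\varepsilon_n\big)\le Cc_0\,b_nb_{n+1}.$$
This proves (14) for small $c_0$.

Gronwall's inequality and the limit $N\to\infty$ give the first bound of Proposition 4. Integrating that bound in time shows that $h^\mu_\alpha\in\mathcal S$ and $(\mu-L)h_\alpha^\mu=[w_\alpha]$. Pair this equation with $\theta^2h^\mu_\alpha$. By (14) and Lemma 3,
$$\tfrac\mu2\|\theta h^\mu_\alpha\|^2+\tfrac12\mathcal D(\theta h_\alpha^\mu)\le\langle\theta h_\alpha^\mu,\theta[w_\alpha]\rangle\le C\,\mathcal D(\theta h_\alpha^\mu)^{1/2}.$$
The second bound follows by Fatou's lemma. ∎

## 4 Computation of the main term and its long-time limit

For a symmetric matrix $D'\ge D^0$, define the two-line state $\Gamma_t(D')\in\mathcal H_2$ by
$$\Gamma_t(D')(\{0,y\})=\int_{[-\pi,\pi]^d}e^{ik\cdot y-2t\,k\cdot D'k}\,\frac{dk}{(2\pi)^d}.$$
Its norm is $O(t^{-d/4})$. The next lemma shows that everything else decays faster over a long time step.

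**Lemma 6** [One time step]. *There is $\sigma=\sigma(d)\in(0,1)$ with the following property. If $T$ is large, $\mu=T^{-\sigma}$ and $4\le M\le\delta(\mu)^{-1/(4d)}$, then*
$$\big\|u(T)-\chi\bar f''(\rho)\,\Gamma_T(D_\mu)\big\|\le K^CM^{-d/4-1/2}\,\|u(T/M)\|+CT^{-d/4}M^{-1}.$$

*Proof.* Write $\delta=\delta(\mu)$ and $Q=\|u(T/M)\|$, and put $\kappa^2=M^{2d+1}/T$. Since $\delta\ge\mu$, we have $\kappa^2\le T^{\sigma-1}$, while $r=KT^{\sigma/2}$. Choose $\sigma$ so small that $\kappa\le1/r$ and $r^C\kappa^{1/2}\le\mu$ for the exponent in Theorem 5. We omit errors $O(T^{-\infty})$, which are absorbed by the last term of the claim.

*Initial data.* Since $\frac d{dt}\|u\|^2=-2\mathcal D(u)$, there is $t_1\in[T/M,2T/M]$ with $\mathcal D(u(t_1))\le MQ^2/T$. Let $F_n$ be the labelled components of $\Pi_{1/t_1}u(t_1)$. They are supported on configurations of diameter at most $\Lambda=K\sqrt{t_1}$, and $\sum_n\|F_n\|^2\le Q^2$.

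Let $F_n^\kappa$ be the restriction of $F_n$ to the frequencies $\max_j|k_j|\le\kappa$. By (6) and Lemma 3,
$$\Big\|u(t_1)-\sum_n\iota F^\kappa_n\Big\|\le CK\kappa^{-1}\sqrt{M/T}\;Q=CKM^{-d}Q .$$

*Comparison with the reference dynamics.* For $t_1\le t\le T$ set
$$v(t)=u(t)-\sum_{n=2}^K\mathcal R\,e^{(t-t_1)H_0}F_n^\kappa .$$
By Theorem 5, $\dot v=Lv+E_1+E_2$, with $\|E_1\|_{-1}\le K^C\delta\kappa Q$ and $\|E_2\|\le K\delta\kappa^2Q$. Therefore
$$\tfrac12\tfrac d{dt}\|v\|^2\le-\mathcal D(v)+\|E_1\|_{-1}\mathcal D(v)^{1/2}+\|E_2\|\|v\|\le\tfrac14\|E_1\|_{-1}^2+\|E_2\|\|v\|.$$
It follows that
$$\|v(T)\|\le C\|v(t_1)\|+K^C\delta\,(\kappa\sqrt T+\kappa^2T)\,Q .$$
Replacing $\mathcal R$ by $\iota$ at the times $t_1$ and $T$ costs at most $K\delta Q$. Since $\delta\le M^{-4d}$, we obtain
$$\Big\|u(T)-\sum_n\iota\,e^{(T-t_1)H_0}F_n^\kappa\Big\|\le K^CM^{-d}Q. \tag{15}$$

*Three or more lines.* Set $x_n=0$, so that $k_1,\dots,k_{n-1}$ are independent momenta. Since $t_1\le T/2$, the multiplier $e^{(T-t_1)H_0}$ is at most $e^{-cT(|k_1|^2+|k_2|^2)}$. The Fourier transform of $F_n$ in $x_1,x_2$ is bounded pointwise by $C\Lambda^d$ times the $\ell^2$ norm in these variables. Plancherel's theorem in the other variables gives
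$$\|e^{(T-t_1)H_0}F_n^\kappa\|\le C(\Lambda^2/T)^{d/2}\|F_n\|\le K^CM^{-d/2}\|F_n\|,\qquad n\ge3 .$$
This is acceptable because $d/2\ge d/4+1/2$.

*Two lines.* Here $H_0=-2k\cdot D_\mu k$. By the conservation law (3) and by (6), $\hat F_2(0)=\chi\bar f''(\rho)+O(T^{-\infty})$. The support condition gives
$$|\hat F_2(k)-\hat F_2(0)|\le C|k|\Lambda^{1+d/2}Q .$$
So replacing $\hat F_2(k)$ by $\hat F_2(0)$ costs $C(\Lambda^2/T)^{d/4+1/2}Q\le K^CM^{-d/4-1/2}Q$. Replacing $T-t_1$ by $T$ and removing the cutoff $|k|\le\kappa$ then costs $CT^{-d/4}M^{-1}$. Inserting these estimates into (15) proves the lemma. ∎

*Proof of Theorem 1.* We apply Lemma 6 twice.

First take $M=\exp((\log T)^{1/100})$. This is allowed by (5), and $M$ exceeds every power of $K$. For large $T$, the function $Z(T)=T^{d/4}\|u(T)\|$ therefore satisfies $Z(T)\le C+\frac12Z(T/M)$. It is bounded on bounded intervals, so it is bounded:
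$$\|u(t)\|\le C(1+t)^{-d/4}. \tag{16}$$
This holds for every local $f$, and also for $L^*$. Since
$$C_{g,f}(t)=\big\langle[e^{tL^*/2}g],[e^{tL/2}f]\big\rangle, \tag{17}$$
we get $|\mathbf c(t)|\le C(1+t)^{-3/2}$. Hence (1) converges absolutely, $|D_\mu-D|\le C\sqrt\mu$, and $D\ge D^0$.

Applied to $w_\alpha$, the bound (16) also gives $\|h^\mu\|\le C\mu^{-1/4}$. This improves (5) to $\delta(\mu)\le C\mu^{1/4}$.

We may now take $M=T^{\sigma/(20d)}$ in Lemma 6. Note that $\|\Gamma_T(D_\mu)-\Gamma_T(D)\|\le C\sqrt\mu\,T^{-d/4}$. With (16) and $\nu=\sigma/(50d)$, we obtain
$$\big\|[e^{TL}f]-\chi\bar f''(\rho)\,\Gamma_T(D)\big\|\le CT^{-d/4-\nu}. \tag{18}$$

Passing to $L^*$ changes the sign of $w$ and transposes the current correlation, so it leaves $D$ unchanged. Thus (18) also holds for $[e^{TL^*}g]$, with $\bar g''$ in place of $\bar f''$. Insert both estimates into (17). The main term is $\chi^2\bar f''\bar g''$ times
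$$\|\Gamma_{t/2}(D)\|^2=\frac12\int_{\mathbb R^d}e^{-2t\,k\cdot Dk}\frac{dk}{(2\pi)^d}+O(t^{-d})=\frac1{2(8\pi t)^{d/2}\sqrt{\det D}}+O(t^{-d}).$$
This proves (2). ∎

*Proof of Corollary 2.* The formula for $\mathbf c$ is (2) with $\bar j''=-2m$. For $\Sigma$ we recall the derivation of the Green–Kubo identity.

Let $\hat S(k,t)=\sum_xe^{ik\cdot x}\,\mathbb E[\xi_0\,e^{tL}\xi_x]$. At momentum $k$, formula (4) reads $L\xi_0=\lambda(k)\xi_0-ik\cdot w+O(|k|^2)$. The corresponding formula for $L^*$ has $\overline{\lambda(k)}$ and $+ik\cdot w$. Applying one generator on each side gives, for fixed $t$,
$$(\partial_t-\lambda(k))^2\hat S=-k\cdot\mathbf c(t)k+O(|k|^3).$$
At $t=0$ we have $\hat S=1$ and $(\partial_t-\lambda)\hat S=0$. Expanding $\log\hat S$ to second order in $k$ yields
$$\Sigma(t)=2D^0t+2\int_0^t(t-t')\,\mathbf c(t')\,dt'=2Dt-2\int_0^\infty\min(t,t')\,\mathbf c(t')\,dt'.$$
Inserting the asymptotics of $\mathbf c$ completes the proof. ∎
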